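\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\swapnumbers

\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb RP}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}

\newtheorem*{thm*}{Theorem \thesubsection}
\newtheorem*{prop*}{Proposition \thesubsection}
\newtheorem*{lem*}{Lemma \thesubsection}
\newtheorem*{cor*}{Corollary \thesubsection}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark \thesubsection}

\begin{document}

\title[Parabolic geometries with closed geodesics]{Projective and contact
projective structures with closed geodesics, and Zoll rigidity of flag
manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
LeBrun and Mason proved that the only Zoll projective structure on $\RP^2$ is
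the standard one. We prove a local version of this in every dimension: a
projective structure on $\RP^n$ near the standard one, all of whose geodesics
close up after one turn, is flat. This is a case of a rigidity theorem for
parabolic geometries on real flag manifolds, which also covers conformal
structures of signature $(p,q)$ with $p,q\geq2$, almost Grassmannian
structures and exceptional geometries. For contact projective structures on
$\RP^{2n+1}$ with arbitrary contact torsion, closed contact geodesics force
flatness near the model if and only if $n\geq2$. Closed chains force it for
all $n$.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
The geodesics of real projective space are closed, and it is an old question
to what extent this characterizes its geometry. For Riemannian metrics the
answer is the wiedersehen theorem of Green in dimension two, and of Berger,
Kazdan, Weinstein and Yang in general, see \cite{Besse}. But closedness is a
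property of unparametrized geodesics, so the question really concerns
projective structures. In this form it was settled for surfaces by LeBrun and
Mason \cite{LM1}: every Zoll projective structure on $\RP^2$ is standard.
Their proof builds a compact complex surface from the geodesics and is tied to
dimension two. The Riemannian proofs rest on the Liouville measure and on the
symmetry of the Jacobi operator, and a general connection has neither. We know
of no nonlinear rigidity result for projective structures in higher
dimensions.

The same question can be asked for other parabolic geometries. For conformal
structures it is the problem of Zollfrei metrics, introduced by Guillemin
\cite{G}. LeBrun and Mason \cite{LM2} proved rigidity on
$(S^2\times S^2)/\mathbb Z_2$ among self--dual metrics. For the contact
projective structures of Fox \cite{Fox} there are two versions. By \cite{CZ},
the geodesics of the subordinate projective structure are the contact
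geodesics together with the chains, and one may require either family to be
closed.

In this article we answer these questions in a neighborhood of the homogeneous
model. Section \ref{2} describes a class of real flag manifolds $G/P$, which
we call planar, and the curves in a parabolic geometry that correspond to the
projective lines in $G/P$. Our main result is Theorem \ref{3.6}: \emph{a
regular normal parabolic geometry on a planar flag manifold, which is close to
the model and whose lines close up after one turn, is isomorphic to the
model.} No symmetry, analyticity or curvature condition is assumed. The
theorem applies to projective structures on $\RP^n$ for all $n\geq3$. It also
applies to conformal structures on $(S^p\times S^q)/\mathbb Z_2$ for all
$p,q\geq2$, without self--duality, and to every maximal parabolic of a split
simply laced group of rank at least three.

Section \ref{4} treats contact projective structures, where the answer depends
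on the dimension. From dimension five on, closed contact geodesics force
flatness even if contact torsion is allowed, see Theorem \ref{4.1}. On $\RP^3$
there are non--flat structures with closed contact geodesics arbitrarily near
the model, depending on a free function, see Proposition \ref{4.2}. So the
contact analog of the theorem of LeBrun and Mason is false. Rigidity is
restored if the chains are closed, see Corollary \ref{4.3}.

The proof has three steps. Closing up restricts the holonomy of the Cartan
connection around each line. By integral geometry on the projective planes in
$G/P$, this makes certain components of the curvature quadratically small. By
Kostant's theorem, these components control the whole curvature.

Several ingredients have precedents. Infinitesimal rigidity of Zoll metrics on
projective spaces is due to Michel \cite{Mi} and Tsujishita \cite{Ts}.
Kiyohara \cite{Ki} proved local rigidity for such metrics, and this is the
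closest nonlinear result. Restriction to real projective subspaces and the BGG
machinery were used for linear X--ray problems by Bailey and Eastwood
\cite{BE} and by Eastwood and Goldschmidt \cite{EG}. Absorbing a loss of
derivatives by interpolation is familiar from boundary rigidity, see
\cite{CDS}.

We stress that our rigidity results are local in the space of structures.
Whether $\RP^n$ with $n\geq3$ carries a Zoll projective structure far from the
standard one is not decided here.

\section{Lines in parabolic geometries}\label{2}
We use the general theory of parabolic geometries as presented in \cite{CS}.
All objects are smooth.

\subsection{Planar flag manifolds}\label{2.1}
Let $\g$ be a real Lie algebra whose complexification is simple of rank at
least three. Fix a maximally non--compact Cartan subalgebra and a compatible
system of simple roots. We write $e_\gamma$ for root vectors, $\la$ for the
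highest root, and $\langle\ ,\ \rangle$ for the Killing form. Let $\al$ be a
simple root such that
\begin{itemize}
\item[(a)] $\al$ and its neighbors in the Dynkin diagram are real roots, so
their root vectors can be chosen in $\g$;
\item[(b)] $\al$ is joined to each neighbor by a simple edge.
\end{itemize}
Let $\p$ be the parabolic subalgebra obtained by crossing $\al$, and let
$\g=\g_-\oplus\g_0\oplus\p_+$ be the decomposition given by the associated
grading. Let $\q$ be the parabolic subalgebra obtained by crossing the
neighbors of $\al$. Let $G$ be the connected adjoint group of $\g$, and let
$P$ and $Q$ be the normalizers of $\p$ and $\q$. We call $M:=G/P$ a
\emph{planar} flag manifold and write $o=eP$.

The space $\q/(\p\cap\q)$ is spanned by the class of $e_{-\al}$, and
$C_0:=Q\cdot o$ is a circle, which we orient. Its translates $gC_0$ are the
\emph{lines} of $M$. For a neighbor $\be$ of $\al$, the root vectors
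$e_{\pm\al}$ and $e_{\pm\be}$ generate a copy of $\mathfrak{sl}(3,\R)$. The
orbit of $o$ under the corresponding group $SL(3,\R)$ is a real projective
plane in $M$, whose projective lines are lines of $M$. The only
one--dimensional Bruhat cell of $M$ has closure $C_0$, and $C_0$ lies in such
a plane. Hence $\pi_1(M)$ has order at most two, and $H^1(M,\R)=0$.

Here are the main examples, with the geometries modeled on them.
\begin{itemize}
\item $\RP^n$ for $n\geq3$: projective structures.
\item $\RP^{2n+1}$ with $\g=\mathfrak{sp}(2n+2,\R)$ and $n\geq2$: contact
projective structures. The lines are those tangent to the contact
distribution.
\item The quadrics $(S^p\times S^q)/\mathbb Z_2$ for $p,q\geq2$: conformal
structures of signature $(p,q)$. The lines are the null geodesics.
\item $G/P$ for any maximal parabolic in a split group of type $A$, $D$ or $E$
and of rank at least three. This includes almost Grassmannian, almost
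spinorial and Lie contact structures, and exceptional $|1|$--graded and
contact geometries.
\end{itemize}
The first two will be called the \emph{projective cases}.

\subsection{Cartan connections near the model}\label{2.2}
Let $\om_0$ be the Maurer--Cartan form of $G$. Every Cartan connection on the
bundle $G\to M$ can be written uniquely as
$$
\om(g)=\om_0(g)+\Ad(g^{-1})\circ\ph,\qquad\ph\in\Omega^1(M,\g),
$$
where we suppress the pullback to $G$. Its curvature corresponds in the same
way to $d\ph+\frac12[\ph,\ph]$. We measure the distance from $\om$ to the
model by the norms $\|\ph\|_{C^k}$. A normal Cartan connection is computed
from a finite jet of the underlying structure. So if, for instance, the
Christoffel symbols of a projective structure are $C^\infty$--close to the
standard ones, then $\ph$ is $C^\infty$--small. For contact structures one
first matches the distributions by Gray's theorem.

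To $\chi\in\Omega^l(M,\g)$ we associate the function
$\hat\chi:G\to\Lambda^l\g_-^*\otimes\g$ given by
$$
\hat\chi(g)(X_1,\dots,X_l)=\Ad(g^{-1})\,\chi(gX_1,\dots,gX_l),
$$
where $gX$ is the velocity of $g\exp(tX)\cdot o$ at $t=0$. It is equivariant
for the Levi subgroup $G_0$. We write $\hat\chi_r$ for its component of
homogeneity $r$. If $\partial$ is the Lie algebra cohomology differential of
$\g_-$ with values in $\g$, then
\begin{equation}\label{d}
\widehat{d\chi}=\partial\hat\chi+D\hat\chi .
\end{equation}
Here $D\hat\chi$ is the alternation of the derivatives of $\hat\chi$ along
left invariant vector fields generated by $\g_-$. The operator $\partial$
preserves homogeneity, and $D$ strictly raises it.

\subsection{Closed lines}\label{2.3}
On the correspondence space $\mathcal CM:=G/(P\cap Q)$, the subbundle
$\om^{-1}(\q)\subset TG$ induces a line field $E_\om$. The projections of its
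leaves to $M$ are the \emph{lines} of $\om$. Equivalently, they are the
projections of the flow lines of $\om^{-1}(e_{-\al})$. For normal projective,
contact projective and conformal Cartan connections, these are the geodesics,
the contact geodesics and the null geodesics, and $\mathcal CM$ is the space
of their directions.

Fix a metric on $\mathcal CM$ which is invariant under a maximal compact
subgroup of $G$. The leaves of $E_{\om_0}$ are the fibers of
$\mathcal CM\to G/Q$, and they all have the same length $L$. We say that the
lines of $\om$ \emph{close up after one turn} if every leaf of $E_\om$ is a
circle of length less than $\frac32L$.

\begin{remark*}
For projective structures on $\RP^n$ near the standard one, this follows from
the Zoll condition that the leaves of $E_\om$ are the fibers of a circle
bundle. Indeed, the space of oriented lines in $\RP^n$ has non--zero Euler
characteristic. So by the theorem of Seifert and Fuller \cite{Fu}, some leaf
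is closed with length close to $L$. The length of the fibers is a continuous
function, and for $\om$ near $\om_0$ no closed leaf has length $\frac32L$.
\end{remark*}

\section{The rigidity theorem}\label{3}

\subsection{Fixing the gauge}\label{3.1}
We first replace $\om$ by an isomorphic Cartan connection for which $\ph$ is
controlled by $d\ph$.

\begin{lem*}
There is a constant $c>0$ with the following property. For every $k\geq1$, any
Cartan connection sufficiently $C^\infty$--close to $\om_0$ is isomorphic to
one whose form $\ph$ is as $C^k$--small as we wish and satisfies
\begin{equation}\label{gauge}
\|\ph\|_{L^2}\leq c\,\|d\ph\|_{L^2}.
\end{equation}
The isomorphism is a bundle automorphism $C^k$--close to the identity.
\end{lem*}
\begin{proof}
Let $\ph_0$ be the given form. For $h:M\to G$ put
$\ph_h=\Ad(h)\ph_0-dh\,h^{-1}$. Consider the equation $d^*\ph_{\exp\xi}=0$ for
functions $\xi:M\to\g$ of mean zero. At $\ph_0=0$, $\xi=0$ its linearization
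in $\xi$ is the Laplacian, up to sign, and this is invertible on functions of
mean zero. By the implicit function theorem in a Sobolev space of high order,
there is a small solution, which is smooth by elliptic regularity. Put
$h=\exp\xi$. Since $\ph_h$ is coclosed and $H^1(M,\R)=0$, Hodge theory gives
$\|\ph_h\|_{L^2}\leq c_0\|d\ph_h\|_{L^2}$ with $c_0$ depending only on $M$.

The bundle automorphism $g\mapsto h(gP)g$ covers the diffeomorphism
$f(x)=h(x)\cdot x$. Put $\ph=(f^{-1})^*\ph_h$. A direct computation shows that
the automorphism pulls back the Cartan connection with form $\ph$ to the one
with form $\ph_0$. As $f$ is $C^1$--close to the identity, \eqref{gauge} holds
with $c=2c_0$.
\end{proof}

\subsection{Negligible quantities}\label{3.2}
Call $\ph$ \emph{admissible} if it lies in a fixed small $C^1$--neighborhood
of zero and satisfies \eqref{gauge}, if $\om$ is regular and normal, and if
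all leaves of $E_\om$ are circles of length less than $\frac74L$. The bound
has been relaxed to allow for the automorphism in Lemma \ref{3.1}. Put
$\ep:=\|\ph\|_{L^2}$.

A smooth function or form $u$ on $M$ which depends on $\ph$ is called
\emph{negligible} if for all $j\geq0$ and $\nu<2$ there are $k$ and $C$ such
that
$$
\|u\|_{C^j}\leq C\ep^\nu\qquad\text{for all admissible $\ph$ with
$\|\ph\|_{C^k}\leq1$.}
$$
For functions on $G$ we require this on every compact subset. We will use
three rules.
\begin{itemize}
\item[(N1)] A smooth expression in a finite jet of $\ph$ which vanishes to
second order at $\ph=0$ is negligible.
\item[(N2)] Continuous linear maps between spaces of smooth sections preserve
negligibility.
\item[(N3)] If $u$ is a continuous linear function of $\ph$, it suffices to
check the estimate for $j=0$.
\end{itemize}
For (N1), Sobolev embedding and interpolation between $L^2$ and $C^k$ give
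$\|\ph\|_{C^j}\leq C\ep^{\nu/2}$ once $k$ is large. Rule (N2) holds because
each seminorm of the image is bounded by some seminorm of the source. For
(N3), interpolate between $\|u\|_{C^0}$ and a high norm $\|u\|_{C^m}$, which
stays bounded if $k$ is large.

Our aim is to show that $d\ph$ is negligible.

\subsection{Holonomy along lines}\label{3.3}
For $\chi\in\Omega^1(M,\g)$ define a smooth function $R\chi:G\to\g/\q$ by
$$
R\chi(g)=\Ad(g^{-1})\int_{gC_0}\chi\quad\bmod\q .
$$

\begin{lem*}
$R\ph$ is negligible.
\end{lem*}
\begin{proof}
Let $g$ range over a compact set. The line fields $E_\om$ and $E_{\om_0}$
differ by $O(\|\ph\|_{C^0})$. Parametrize their leaves through $g(P\cap Q)$ by
arc length. By Gronwall's inequality, they stay $O(\|\ph\|_{C^0})$--close up
to time $2L$. The leaf of $E_\om$ closes at a time $T<\frac74L$, so
$T=L+O(\|\ph\|_{C^0})$. Its projection $\gamma$ to $M$ and the line $gC_0$
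therefore bound an annulus of area $O(\|\ph\|_{C^0})$. By Stokes' theorem,
\begin{equation}\label{stokes}
\int_\gamma\ph=\int_{gC_0}\ph+O(\|\ph\|_{C^1}^2).
\end{equation}

Lift the leaf to a curve $g(t)$ in $G$ with $g(0)=g$. Then $\om(g'(t))\in\q$
and $g(T)\in gQ$. Let $a(t)\in G$ be the solution of
$a^{-1}a'=\ph(\gamma'(t))$ with $a(0)=e$. The left logarithmic derivative of
$a(t)g(t)$ is
$$
\Ad(g(t)^{-1})\ph(\gamma'(t))+\om_0(g'(t))=\om(g'(t))\in\q .
$$
Thus $a(T)g(T)\in gQ$, and hence $a(T)\in gQg^{-1}$. On the other hand,
$$
\log a(T)=\int_\gamma\ph+O(\|\ph\|_{C^0}^2).
$$
Together with \eqref{stokes} this gives $R\ph(g)=O(\|\ph\|_{C^1}^2)$. The
claim follows from the interpolation inequality for $\ph$ and (N3).
\end{proof}

Normality of $\om$ was not used in this proof.

\subsection{Integral geometry in a projective plane}\label{3.4}
Let $V=\R^3$ and $a\in\{0,1,2\}$. Let $\eta$ be a one--form on $\RP^2$ with
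values in the complexification of $S^aV^*$. Pull it back to the unit sphere
and write $d\eta=f\,\mathrm{vol}$. The antipodal map reverses the orientation,
so $f$ is odd. For $0\neq\xi\in V^*$ put
$$
c(\xi)=\int_{\{x\in S^2:\ \xi(x)>0\}}f\,\mathrm{vol}.
$$
By Stokes' theorem, this is twice the integral of $\eta$ over the suitably
oriented projective line $\xi=0$.

\begin{lem*}
(1) $f$ is a continuous linear function of $c$ in the $C^\infty$--topology.

\noindent
(2) Let $a\in\{1,2\}$. Then $f$ is a continuous linear function of the pair
$(r,u)$, where $r(\xi)$ is the class of $c(\xi)$ modulo the line spanned by
$\xi^a$, and $u(x)=f(x)(x,\dots,x)$.
\end{lem*}
\begin{proof}
(1) This is Funk's inversion of the hemispherical transform. By the
Funk--Hecke formula, $f\mapsto c$ acts on spherical harmonics of odd degree
$l$ as multiplication by
$$
2\pi\int_0^1P_l(t)\,dt=\frac{2\pi}{l+1}P_{l-1}(0),
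$$
where the $P_l$ are the Legendre polynomials. These numbers are non--zero and
of order $l^{-3/2}$. So the transform is an automorphism of the space of
smooth odd functions.

(2) Write $c(\xi)=h(\xi)\,\xi^a+\tilde r(\xi)$ with $\tilde r(\xi)$ orthogonal
to $\xi^a$. Then $\tilde r$ is equivalent to $r$, and $h$ is homogeneous of
degree $-a$. Let $\operatorname{div}$ denote the contraction of
$\partial/\partial\xi$ with one tensor index. Differentiating the definition
of $c$ gives
$$
\operatorname{div}^ac\,(\xi)=\int_{S^2}\delta^{(a-1)}(\xi(x))\,u(x)\,
\mathrm{vol}.
$$
For $|\xi|=1$ the right hand side is a rotation invariant convolution of $u$
with a distribution. So it is a continuous linear function of $u$.

Now apply Euler's identity. For $a=1$ it gives
$\operatorname{div}(h\xi)=(3-1)h=2h$. For $a=2$ it gives
$\operatorname{div}(h\xi^2)=(4-2)h\xi$ and then
$\operatorname{div}^2(h\xi^2)=2(3-2)h=2h$. In both cases
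$$
2h=\operatorname{div}^ac-\operatorname{div}^a\tilde r .
$$
Hence $h$, and with it $c$, is a continuous linear function of $(r,u)$. Part
(1) completes the proof.
\end{proof}

\subsection{Curvature along the planes}\label{3.5}
Fix a neighbor $\be$ of $\al$. Let $U$ be the submodule of the
complexification of $\g$ generated by $e_\la$ under the copy of
$\mathfrak{sl}(3,\R)$ from \ref{2.1}. It is irreducible with highest weight
$(a,b)=(\la(\al^\vee),\la(\be^\vee))$. For $\chi\in\Omega^1(M,\g)$ and
$Z\in U$, define a function on $G$ by
$$
\ell_Z\chi=\big\langle\widehat{d\chi}\,(e_{-\al},e_{-\al-\be}),Z\big\rangle .
$$

\begin{prop*}
Suppose that $R\chi$ is negligible. In the projective cases, suppose also that
$\ell_{e_\la}\chi$ is negligible. Then $\ell_Z\chi$ is negligible for every
$Z\in U$.
\end{prop*}
\begin{proof}
The annihilator of $\q$ under the Killing form is the nilradical
$\mathfrak n$ of $\q$. After complexification, it is spanned by the root
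vectors whose root has a positive coefficient at some neighbor of $\al$.

We claim that $U\subset\mathfrak n$ outside the projective cases. If $\al$ has
a second neighbor, then every weight of $U$ has the same positive coefficient
there as $\la$. Otherwise $\al$ is an end node, and $\be$ is not, since the
rank is at least three. Let $m$ be the coefficient of $\be$ in $\la$. The
lowest weight of $U$ is $\la-(a+b)(\al+\be)$, so the claim holds if $m>a+b$.
Outside the types $A$ and $C$, the root $\la$ is a fundamental weight, so
$a+b\leq1$, and its coefficients at the inner nodes are at least two. In the
types $A$ and $C$, an end node with a simple edge gives exactly the projective
cases. This proves the claim.

In the projective cases we have $b=0$ and $m=a$, with $a=1$ in type $A$ and
$a=2$ in type $C$. So $U$ is the complexification of $S^aV$. Let
$v_1,v_2,v_3$ be the standard weight basis of $V$, so that $e_\la$ corresponds
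to $v_1^a$, the point $o$ to $v_1$, and $C_0$ to the span of $v_1$ and $v_2$.
The weight of $v_1^iv_2^jv_3^l$ has coefficient $a-l$ at $\be$. Hence
$U\cap\mathfrak n$ is spanned by all monomials except $v_3^a$. This is the
annihilator of $\xi^a$, where $\xi=0$ is the equation of $C_0$.

For $g\in G$, pull back $\chi$ along the map $\RP^2\to M$,
$s\cdot o\mapsto gs\cdot o$, apply $\Ad(g^{-1})$, and pair with $U$. This
gives a one--form $\eta_g$ on $\RP^2$ with values in $U^*$. For $s\in SO(3)$
and $Z\in U\cap\mathfrak n$ we have
$$
\int_{sC_0}\eta_g\big(\Ad(s)Z\big)=\langle R\chi(gs),Z\rangle .
$$
Moreover, for every $Z\in U$, the density of $d\eta_g$ at $s\cdot o$,
evaluated on $\Ad(s)Z$, is a fixed non--zero multiple of $\ell_Z\chi(gs)$.

If $U\subset\mathfrak n$, then all line integrals of $\eta_g$ are given by
$R\chi$, and we apply part (1) of Lemma \ref{3.4} to each scalar component. In
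the projective cases, $R\chi$ gives $r$ and $\ell_{e_\la}\chi$ gives $u$, so
part (2) applies. The operators in that lemma do not depend on the parameter
$g$, so they commute with differentiation in $g$. Thus $\ell_Z\chi$ is a
continuous linear function of negligible data, and (N2) finishes the proof.
\end{proof}

\subsection{From the planes to the full curvature}\label{3.6}
We need Kostant's theorem \cite{Ko} in the following form, see
\cite[Section 3.3]{CS}. The differential $\partial$ and the codifferential
$\partial^*$ preserve homogeneity, and there is a $G_0$--invariant
decomposition
$$
\Lambda^2\g_-^*\otimes\g=\operatorname{im}\partial\oplus\mathbb H\oplus
\operatorname{im}\partial^*,\qquad\mathbb H=\ker\partial\cap\ker\partial^*.
$$
The map $\partial^*$ is injective on the first summand, and $\partial$ is
injective on the last. The complexification of $\mathbb H$ is a direct sum of
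pairwise non--isomorphic irreducible $\g_0$--modules $\mathbb H_\be$, one for
each neighbor $\be$ of $\al$. Identify $\g_-^*$ with $\p_+$, and let $s_\al$,
$s_\be$ be the simple reflections. Because of assumption (b) in \ref{2.1},
the module $\mathbb H_\be$ contains the vector
\begin{equation}\label{kostant}
e_\al\wedge e_{\al+\be}\otimes e_{-w\la},\qquad w=s_\al s_\be .
\end{equation}
The two--form part of this vector is tangent to one of our planes, and
$e_{w\la}$ lies in $U$. This is why integral geometry on planes suffices.

\begin{thm*}
Let $M=G/P$ be a planar flag manifold. There are $k\in\mathbb N$ and
$\delta>0$ with the following property. If $\om$ is a regular normal Cartan
connection on $G\to M$ with $\|\ph\|_{C^k}<\delta$, and if the lines of $\om$
close up after one turn, then $\om$ is isomorphic to $\om_0$.
\end{thm*}
\begin{proof}
Consider admissible forms $\ph$, and put $F=\widehat{d\ph}$. The curvature
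function $\kappa$ of $\om$ is obtained by inserting the vector fields
$\om^{-1}(X)$ into $d\ph+\frac12[\ph,\ph]$ and applying $\Ad(g^{-1})$. So
$\kappa-F$ is negligible by (N1). Regularity and normality now show that $F_r$
is negligible for $r\leq0$, and that $\partial^*F_r$ is negligible for all
$r$.

We prove by induction that every $F_r$ is negligible. Assume this for all
homogeneities below $r$. Apply \eqref{d} to the closed form $d\ph$. It
expresses $\partial F_r$ through derivatives of the $F_s$ with $s<r$, so
$\partial F_r$ is negligible. Hence $F_r$ differs from its component $F_r^H$
in $\mathbb H$ by a negligible function.

Let $\be$ be a neighbor for which $\mathbb H_\be$ has homogeneity $r$.
Consider the linear functional
$$
\mu_\be(\Phi)=\langle\Phi(e_{-\al},e_{-\al-\be}),e_{w\la}\rangle .
$$
It does not vanish on the vector \eqref{kostant}, and it only depends on the
component of $\Phi$ of homogeneity $r$. Thus
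$\mu_\be(F_r)=\ell_{e_{w\la}}\ph$. We claim that this is negligible. Outside
the projective cases, this follows from Lemma \ref{3.3} and Proposition
\ref{3.5}. In the projective cases, $w\la=\la-a\al$ has degree zero, so $r=2$.
The function $\ell_{e_\la}\ph$ is then a component of $F_{2-a}$, which is
negligible by induction. So Proposition \ref{3.5} applies here as well.

It follows that $\mu_\be(F_r^H)$ is negligible. By equivariance, the same is
true with $\mu_\be$ replaced by any of its $G_0$--translates. Within the part
of $\mathbb H$ of homogeneity $r$, complexified, the common kernel of all
these translates, for all such $\be$, is a $\g_0$--submodule. It contains none
of the $\mathbb H_\be$, so it is zero. Finitely many translates therefore
determine $F_r^H$. Hence $F_r^H$ is negligible, and the induction is complete.

Since a compact subset of $G$ projects onto $M$, the form $d\ph$ is
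negligible. By \eqref{gauge} there are $k_0$ and $C$ such that
$$
\ep\leq c\,\|d\ph\|_{L^2}\leq C\ep^{3/2}
$$
for all admissible $\ph$ with $\|\ph\|_{C^{k_0}}\leq1$. If also
$\ep<C^{-2}$, this forces $\ph=0$. By Lemma \ref{3.1}, a Cartan connection as
in the theorem is isomorphic to one with such a form $\ph$, provided that $k$
is large and $\delta$ is small.
\end{proof}

For the two most classical geometries we obtain the following statement, using
Remark \ref{2.3} for the first part.

\begin{cor*}
(1) For $n\geq3$, every Zoll projective structure on $\RP^n$ which is
sufficiently $C^\infty$--close to the standard one is isomorphic to it.

\noindent
(2) For $p,q\geq2$, every conformal structure on
$(S^p\times S^q)/\mathbb Z_2$ which is sufficiently $C^\infty$--close to the
standard one, and whose null geodesics close up after one turn, is isomorphic
to the standard one.
\end{cor*}

\begin{remark*}
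One cannot replace $G/P$ by its double cover. There are non--round Zoll
metrics on $S^n$ near the round one \cite[Chapter 4]{Besse}, and non--flat
Zollfrei metrics on $S^2\times S^2$ near the standard one \cite{LM2}. In the
proof, the function $f$ of \ref{3.4} would acquire an even part, which the
integrals over great circles do not detect.
\end{remark*}

\section{Contact projective structures}\label{4}
Let $M=\RP^{2n+1}$ with its standard contact distribution $H$ and contact form
$\theta$. Contact projective structures with vanishing contact torsion
correspond to regular normal parabolic geometries, see \cite{Fox} and
\cite{CZ}. For these, and for $n\geq2$, Theorem \ref{3.6} applies directly. We
now remove the assumption on the torsion and then turn to the case $n=1$.

\subsection{Contact torsion}\label{4.1}
By Theorems A and 2.1 of \cite{Fox}, a contact projective structure with
underlying distribution $H$ has a distinguished representative connection
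$\nabla$ with $\nabla\theta=0$ and $\nabla d\theta=0$. If $T$ is its torsion,
the contact torsion is the tensor
$$
\tau(X,Y,Z)=d\theta(T(X,Y),Z),\qquad X,Y,Z\in H .
$$
It is skew in $X$ and $Y$, trace--free, and has vanishing cyclic sum. For
$n\geq2$, the tensors with these symmetries form the irreducible
representation of $Sp(2n,\R)$ with Young diagram $(2,1)$. Define a section $B$
of $H^*\otimes\mathfrak{sp}(H)$ by
$$
d\theta(B(X)Y,Z)=\tfrac13\big(\tau(X,Y,Z)+\tau(X,Z,Y)\big).
$$
The cyclic identity gives $d\theta(B(X)Y-B(Y)X,Z)=\tau(X,Y,Z)$. So the partial
connection $\nabla-B$ defines a contact projective structure with vanishing
contact torsion.

\begin{thm*}
Let $n\geq2$. Consider a contact projective structure on $\RP^{2n+1}$, with
arbitrary contact torsion, which is sufficiently $C^\infty$--close to the
standard one. If its contact geodesics close up after one turn, then it is
isomorphic to the standard one.
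\end{thm*}
\begin{proof}
By Gray's theorem we may assume that the contact distribution is $H$. Let
$\om$ be the normal Cartan connection of the structure defined by $\nabla-B$.
View $B$ as an equivariant function $G\to\g_{-1}^*\otimes\g_0$. Apply Lemma
\ref{3.1} to $\om$, and transport $B$ by the same automorphism. Using a fixed
splitting of filtered bundles over $M$, lift $B$ to a $P$--equivariant
function $b:G\to(\g/\p)^*\otimes\p$ whose component of homogeneity one is $B$.

The form $\tilde\om=\om+b\circ\om$ is again a Cartan connection. Since
$\p_+\subset\q$, its lines depend on $b$ only through $B$. Passing from $\om$
to $\tilde\om$ adds $B$ to the induced partial connections on the contact
distribution. So the lines of $\tilde\om$ are the given contact geodesics.
Let $\ph$ and $\ph+\chi$ be the one--forms corresponding to $\om$ and
$\tilde\om$.

We use the conventions of \ref{3.2} for the pair $(\ph,B)$, with
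$\ep=\|\ph\|_{L^2}+\|B\|_{L^2}$. Now $\om$ is required to be regular and
normal, while the closing condition is imposed on $\tilde\om$. By Lemma
\ref{3.3}, $R(\ph+\chi)$ is negligible. By (N1), $\hat\chi-b$ is negligible.
Formula \eqref{d} then shows that, up to negligible terms, $\widehat{d\chi}$
has no components of homogeneity $\leq0$, and its component of homogeneity one
is $\partial B$. The module $\mathbb H$ lies in homogeneity two. So the first
steps of the induction in \ref{3.6}, which do not use the closing condition,
show that $(\widehat{d\ph})_r$ is negligible for $r\leq1$.

The function $\ell_{e_\la}(\ph+\chi)$ is a component of homogeneity zero, so
it is negligible. By Proposition \ref{3.5}, so is
$\ell_{e_{\la-\al}}(\ph+\chi)$. This is a component of homogeneity one. Up to
negligible terms it equals
$$
\big\langle\partial B(X,Y),e_{\la-\al}\big\rangle,\qquad X=e_{-\al},\quad
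Y=e_{-\al-\be}.
$$
Pairing an element of $\g_{-1}$ with $e_{\la-\al}$ amounts to taking its
symplectic product with $X$. So the last expression is a non--zero multiple of
$\tau(X,Y,X)$. The vectors $X$ and $Y$ span an isotropic plane, and the
functional $\tau\mapsto\tau(X,Y,X)$ is non--zero on the irreducible
representation with Young diagram $(2,1)$. Its $G_0$--translates therefore
determine $\tau$, and $B$ is negligible.

Consequently $\chi$ is negligible, and hence so is $R\ph$. The proof of
Theorem \ref{3.6} now shows that $d\ph$ is negligible. We obtain
$\ep\leq C\ep^{3/2}$, and thus $\ph=0$ and $B=0$ for structures close enough
to the model.
\end{proof}

\subsection{Dimension three}\label{4.2}
For $n=1$ the contact distribution contains no isotropic planes, and the
conclusion of Theorem \ref{4.1} fails.

Consider the Hopf fibration $\pi:\RP^3\to S^2$ as a principal circle bundle.
The standard contact form $\theta$ is a connection form, and
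$d\theta=\pi^*\Omega$ for a constant multiple $\Omega$ of the round area form.
The standard contact geodesics are the horizontal lifts of the great circles.
Each of them closes up after one turn around its great circle.

Let $\rho$ be a positive even function on $S^2$ with mean value one. Then
$(\rho-1)\Omega$ is exact, and it changes sign under the antipodal map $A$. So
$(\rho-1)\Omega=d\eta$ for a one--form with $A^*\eta=-\eta$, which we can take
small if $\rho$ is close to $1$. The connection form
$\theta_\rho=\theta+\pi^*\eta$ has curvature $\rho\,\Omega$, so it is a
contact form.

\begin{prop*}
The $\theta_\rho$--horizontal lifts of the great circles define a contact
projective structure on $\RP^3$ whose contact geodesics are all closed. For
$\rho$ near $1$, it is near the standard structure and its contact geodesics
close up after one turn. It is not locally flat unless
$\rho(x)=|\det S|\,|Sx|^{-3}$ for some $S\in GL(3,\R)$.
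\end{prop*}
\begin{proof}
Identify $\ker\theta_\rho$ with $\pi^*TS^2$. Give it the pullback of the
Levi--Civita connection, and declare the generator of the circle action to be
parallel. The horizontal lifts of the great circles are geodesics of this
linear connection, so they define a contact projective structure.

The antipodal map preserves each oriented great circle and changes the sign of
$\eta$. So $\eta$ integrates to zero over every great circle. Hence
$\theta_\rho$ and $\theta$ have the same holonomy around great circles, and
every lift closes up after one turn.

Suppose that the structure is locally flat. Then its universal cover is the
model $S^3$. The deck transformation is a linear involution without fixed
rays, so it is $-\mathrm{id}$. The circle action lifts to a compact
one--parameter subgroup of $Sp(4,\R)$, which is conjugate to a diagonal
subgroup of $U(2)$. Its two weights have the same absolute value because the
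action on $\RP^3$ is free. They have the same sign because the action is
transverse to the contact distribution. So the structure together with its
circle action is isomorphic to the standard one with the Hopf action.

The isomorphism descends to a diffeomorphism of $S^2$ which preserves great
circles and pulls back $\Omega$ to $\pm\rho\,\Omega$. Such a diffeomorphism is
of the form $x\mapsto Sx/|Sx|$, and its Jacobian is $|\det S|\,|Sx|^{-3}$ in
absolute value.
\end{proof}

In particular, assumption (b) in \ref{2.1}, which provides the planes, cannot
simply be omitted for groups of rank two.

\subsection{Closed chains}\label{4.3}
By Corollary 3.3 of \cite{CZ}, the chains of a contact projective structure
are the geodesics of the subordinate projective structure which are transverse
to the contact distribution. We use the notion of closing up after one turn
that comes from this projective structure.

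\begin{cor*}
Let $n\geq1$. A contact projective structure on $\RP^{2n+1}$ which is
sufficiently $C^\infty$--close to the standard one, and whose chains close up
after one turn, is isomorphic to the standard one.
\end{cor*}
\begin{proof}
The subordinate projective structure is close to the standard one. The
directions of chains are dense in the projectivized tangent bundle, and the
corresponding leaves are closed with length near $L$. By continuity, all
leaves have this property. Since $2n+1\geq3$, Theorem \ref{3.6} allows us to
assume that the subordinate projective structure is the standard one. The
contact geodesics are then projective lines, and a line which is tangent to
the contact distribution at one point is tangent to it everywhere.

Let $\sigma(x)$ be the projective hyperplane tangent to the contact
distribution at $x$. We have just seen that $y\in\sigma(x)$ if and only if
$x\in\sigma(y)$. This symmetry implies
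$\sigma(x)\cap\sigma(y)\subset\sigma(z)$ for every $z$ on the line through $x$
and $y$. If $\sigma(x)=\sigma(y)$ for some $x\neq y$, then $\sigma$ is
constant along this line, and its direction lies in the kernel of the Levi
bracket. This is impossible, so $\sigma$ is injective.

Thus $\sigma$ is a collineation onto the dual projective space. By the
fundamental theorem of projective geometry, it is induced by a non--degenerate
bilinear form. The form is skew because $x\in\sigma(x)$ for all $x$. So the
contact distribution comes from a linear symplectic form, and the contact
geodesics are its isotropic lines. This is the standard structure.
\end{proof}

Combining this with Proposition \ref{4.2}, each of the non--flat structures
constructed there with $\rho$ near $1$ has a chain which does not close up
after one turn, although all its contact geodesics do.

\end{document}
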